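# Viro's conjecture fails for maximal real algebraic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Viro conjectured in 1980 that a simply connected real projective surface satisfies $b_1(\mathbb RX)\le h^{1,1}(X)$. Counterexamples have been known since 1993, but none is maximal in the sense of Smith–Thom, and the conjecture for maximal surfaces has remained open. We disprove it. For every $m\ge1$ we construct a simply connected maximal surface of general type with $b_1(\mathbb RX)=h^{1,1}(X)+8m$, or equivalently $\chi(\mathbb RX)=\sigma(\mathbb CX)-16m$.

## 1. Introduction

Let $X$ be a nonsingular real projective variety. Betti numbers are taken with $\mathbb Z/2$ coefficients, and $b_*$ denotes their sum. The Smith–Thom inequality says that $b_*(\mathbb RX)\le b_*(\mathbb CX)$. If equality holds, $X$ is called *maximal*, or an *M-variety*. An M-variety of even dimension satisfies Rokhlin's congruence
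$$\chi(\mathbb RX)\equiv\sigma(\mathbb CX)\pmod{16},$$
where $\sigma$ is the signature. See [DK] for both facts.

For a simply connected M-surface we have $2b_0(\mathbb RX)+b_1(\mathbb RX)=2+2p_g+h^{1,1}$ and $\sigma=2+2p_g-h^{1,1}$. Hence
$$b_1(\mathbb RX)-h^{1,1}=2\bigl(p_g+1-b_0(\mathbb RX)\bigr)=\tfrac12\bigl(\sigma(\mathbb CX)-\chi(\mathbb RX)\bigr).\tag{1}$$

**Viro's conjecture for M-surfaces** ([Vi1]; see [Re1] and [Br2, §3]). *Every simply connected M-surface satisfies $b_1(\mathbb RX)\le h^{1,1}$. Equivalently, $\chi(\mathbb RX)\ge\sigma(\mathbb CX)$.*

### Previous results

Viro's inequality generalizes Ragsdale's 1906 conjecture on ovals of plane curves. Without maximality it is false. Itenberg found counterexamples among double planes and surfaces in $\mathbb P^3$ [It1, It2]. Further ones are due to Bihan [Bi], Brugallé [Br1] and Renaudineau [Re1, Re2]. None of these is maximal, and the maximal case is recorded as open in [Re1] and [Br2].

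The inequality does hold for the standard sources of M-surfaces.

* Primitive patchworking, and more generally any nonsingular tropical limit, gives $\chi=\sigma$ (Itenberg [It2], Bertrand [Be], Renaudineau–Shaw [RS], Brugallé [Br2]).
* Regular elliptic surfaces without multiple fibres satisfy it (Kharlamov; see [AM]).
* Haas [Ha] proved Ragsdale's bound on even ovals for maximal curves obtained by primitive patchworking. Demory [De] recently showed that non-primitive combinatorial patchworking gives no new isotopy types of maximal curves of even degree.

### Results

**Theorem 1.** *For every integer $m\ge1$ there is a simply connected minimal real projective surface $X_m$ of general type which is maximal and has*
$$K^2=87m-24,\qquad p_g=23m-4,\qquad h^{1,1}=143m-6,$$
$$b_0(\mathbb RX_m)=19m-3,\qquad b_1(\mathbb RX_m)=151m-6 .$$
*In particular, $b_1(\mathbb RX_m)=h^{1,1}+8m$ and $\chi(\mathbb RX_m)=\sigma(\mathbb CX_m)-16m$.*

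For example, $X_1$ has $h^{1,1}=137$ and $b_1(\mathbb RX_1)=145$. Every positive excess allowed by Rokhlin's congruence occurs, and the excess grows linearly with $h^{1,1}$.

**Corollary 2.** *In every even dimension $2k\ge2$, the values of $\chi(\mathbb RX)-\sigma(\mathbb CX)$ on simply connected nonsingular projective M-varieties are exactly the multiples of $16$.*

*Proof.* For surfaces, Theorem 1 gives the negative multiples. The others are given by maximal Jacobian elliptic surfaces, which exist with $b_0=\chi(\mathcal O)+4j$ whenever $0\le j\le\chi(\mathcal O)$ [BM]. Taking the product with $\mathbb P^{2k-2}$ preserves $\chi$, $\sigma$ and maximality. ∎

The surfaces $X_m$ are double covers of blown-up Hirzebruch surfaces. We do not settle Ragsdale's conjecture for maximal plane curves, nor Viro's inequality for M-surfaces in $\mathbb P^3$.

### Method

We glue the branch curve from two pieces along a section of a ruled surface.

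The first piece (§3) contains a variant of Brugallé's trigonal curve [Br1], multiplied as in his paper by an odd power of the base coordinate. We complete it by Harnack-type patchworking. This piece meets the gluing section on two different real components, which is the obstacle to keeping the glued curve maximal.

The new ingredient is a second piece (§4) whose normalization is *disconnected*, with one component for each of those two real components. The glued curve then has maximal normalization (§5). It also has singular points, each with three tangent branches, and we do not smooth them. Resolving such a point adds a rational curve to the branch locus, as in Persson's double covers [Pe]. The real circles of these rational curves make the double cover maximal (§6).

## 2. Conventions and gluing

Fix $m\ge1$ and put $n=4m$. Let $\Sigma$ be the Hirzebruch surface with a section $E$ of square $-n$, and let $Z=\Sigma\smallsetminus E$. Then $Z$ has two charts, $(x,y)$ and $(1/x,\,y/x^n)$. We call $\{y=0\}$ the *axis*.

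Let $\mathcal P_h$ be the space of real polynomials
$$\sum_{j=0}^h f_j(x)y^j,\qquad \deg f_j\le (h-j)n .$$
Such a polynomial defines a curve in $Z$, which is compact if $f_h\ne0$. Since $n$ is even, $\mathbb RZ$ is a cylinder, on which the signs of $y$ and of elements of $\mathcal P_h$ are well defined.

A *gap* of a real polynomial in $x$ is an interval between two consecutive real roots. Let $f=\sum_{j=0}^k f_j(x)y^j$ be a real polynomial, and let $\kappa=\pm1$.

* An *oval* of $f$ is a compact connected component of $\{f=0\}\subset\mathbb R^2$ on which $df\neq0$.
* A *lower cap on side $\kappa$* over a gap $(x',x'')$ of $f_0$ is a compact nonsingular arc of $\{f=0\}$ from $(x',0)$ to $(x'',0)$ whose interior lies in $\{\kappa y>0\}$. Its *sign* is the sign of $\kappa f_0$ on the gap.
* An *upper cap on side $\kappa$* over a gap $(x',x'')$ of $f_k$ is a nonsingular arc of $\{f=0\}\subset\mathbb R^2$ whose ends tend to $(x',\kappa\infty)$ and $(x'',\kappa\infty)$. It may cross the axis. Its *sign* is the sign of $\kappa f_k$ on the gap.

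The roots at the ends of caps will always be simple. Caps over adjacent gaps then lie on opposite sides, so they have the same sign.

The next lemma is the simplest case of Viro's patchworking [Vi2]. We include the proof because we use it again in §5.

**Lemma 3.** *Let $f(x,y)$ and $g(x,w)$ be real polynomials, with $g$ of degree $k\ge1$ in $w$. Suppose that the coefficient of $w^k$ in $g$ equals $\varphi(x)=f(x,0)$ and has simple roots. For small $\varepsilon>0$, the polynomial*
$$G(x,w)=g(x,w)+w^k\bigl(f(x,\varepsilon w)-\varphi(x)\bigr)$$
*has the following properties.*

1. *The ovals and lower caps of $g$ persist in $G$. So do those ovals and upper caps of $f$ that avoid the axis, after the substitution $y=\varepsilon w$.*
2. *An upper cap of $g$ and a lower cap of $f$ over the same gap and on the same side $\kappa$ merge into an oval of $G$. Just inside this oval, $G$ has the sign that $\kappa^k\varphi$ has on the gap.*

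*Proof.* Restrict $x$ to a large compact interval, put $y=\varepsilon w$, and fix a small $\lambda>0$. Consider three zones as $\varepsilon\to0$.

In the zone $|w|\le1/\lambda$, the polynomial $G$ tends to $g$. In the zone $|y|\ge\lambda$, the function $G/w^k$ tends to $f$. Near $y=\infty$ we use the coordinate $1/y$ and divide by the top power of $y$. The derivatives also converge in both zones, which proves the first assertion.

In the *neck* $\varepsilon/\lambda\le|y|\le\lambda$ we have
$$G/w^k=\varphi+O(\lambda),\qquad \partial_x(G/w^k)=\varphi'+O(\lambda).$$
So on each side of the axis, the zero set in the neck consists of one arc near each real root of $\varphi$. Each arc is a graph over $y$ and joins the corresponding ends in the other two zones. This gives the oval in the second assertion. A horizontal line in the neck on side $\kappa$ crosses the oval exactly twice. The segment between the crossings is therefore inside it, which gives the sign. ∎

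## 3. The first piece

**Proposition 4.** *There is $f\in\mathcal P_6$, defining a nonsingular compact curve $B_f\subset Z$, with the following properties.*

* **(a)** *$f(x,0)=\beta(x)c(x)$. Here $\beta$ has degree $n$ and simple roots $0<x_1<\dots<x_n$, and $c$ is monic of degree $5n$ with simple roots $z_1<\dots<z_{5n}<0$.*
* **(b)** *$f$ has a positive lower cap over every gap of $\beta$, and a negative lower cap over every gap of $c$.*
* **(c)** *$f$ has $15n-6$ ovals avoiding the axis. The function $yf$ is positive just inside exactly $\frac72n-3$ of them.*

*Proof.* Put
$$P(x)=\prod_{i=1}^n(x-i),\qquad N(x)=\prod_{i=1}^{2n}(x+i).$$
Then $P>0$ for $x\le0$, and $N>0$ for $x\ge0$.

**Step 1: a trigonal curve.** Let $Q=y(y-P)+\tau N$ with $\tau>0$ small. Its discriminant $P^2-4\tau N$ has $2n$ simple roots, one on each side of each of $1,\dots,n$.

Thus $Q$ has $n-1$ ovals, one over each gap of $P$. Each lies strictly between the axis and the graph $y=P$. Over the two unbounded intervals where the discriminant is nonnegative, $\{Q=0\}$ consists of two branches $y_1\le y_2$, joined over the finite endpoint. They satisfy
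$$y_1+y_2=P>0,\qquad y_1y_2=\tau N .$$
So $y_1$ crosses the axis exactly at the roots of $N$, and $y_2$ crosses the graph $y=P$ over the same roots.

The polynomial $(y-P)Q$ is negative in the $2n-1$ digons between $y_2$ and $P$. For sufficiently small $\tau'>0$, put
$$C_0=(y-P)Q+\tau'\in\mathcal P_3 .$$
This curve is nonsingular, and the digons have become ovals. In all we have $3n-2$ ovals, and they avoid the axis.

The curve meets each of the fibres $x=0$ and $x=\infty$ in three points with positive ordinate. Number the three points of each triple by increasing $|y|$. Apart from the ovals, the real curve consists of arcs forming the following pattern.

> $(*)$ In $\{x>0\}$, a short arc joins the first and second points of each triple, and a long arc joins the two third points. In $\{x<0\}$, a short arc joins the second and third points of each triple, and a long arc joins the two first points. The short arcs avoid $y=0$ and $y=\infty$.

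The long arc in $\{x>0\}$ is close to $y=P$ and crosses the axis $n$ times. The long arc in $\{x<0\}$ is close to $y_1$ and crosses the axis $2n$ times. Along each arc the crossings come in the order of their abscissas.

We record the sign of $-xyC_0$.

| Place | Reason | Sign |
|---|---|---|
| Inside the ovals in $x>0$ | $y(y-P)<0$ and $Q<0$ | $-$ |
| Inside the ovals in $x<0$ | $y>0$ and $C_0<0$ | $-$ |
| Within a lower cap in $x>0$, near the axis | $y(y-P)<0$ and $Q>0$ | $+$ |
| Within a lower cap in $x<0$, near the axis | $yN>0$ and $C_0\approx-\tau PN$ | $-$ |

**Step 2: adding $3n$ strips.** Let $p$ be a monic cubic with roots $0<v_1<v_2<v_3$. The curve $xp(y)+p(-y)=0$ is the graph
$$x=\prod_{j=1}^3\frac{y+v_j}{y-v_j}.\tag{2}$$
It meets $x=\infty$ at the points $v_j$, and $x=0$ at the points $-v_j$. We have $x>0$ exactly when $v_1<|y|<v_2$ or $|y|>v_3$. So this curve also has pattern $(*)$. Its long arc in $\{x>0\}$ crosses $y=\infty$ once and avoids the axis. Its long arc in $\{x<0\}$ crosses the axis once and avoids $y=\infty$.

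Now take $p(y)=C_0(0,y)$ and $p_\infty(v)=(v-1)(v^2-v+\tau)$. These are the restrictions of $C_0$ to the fibres $x=0$ and $x=\infty$. For small $\theta>0$ put
$$C=C_0+\sum_{i=1}^{3n-1}\theta^{i^2}x^{-i}p\bigl((-1)^iy\bigr)+\theta\,x^{3n+1}p_\infty(-y/x^n).$$
The exponents of $\theta$ define a convex subdivision of the Newton polygon of $C$. Its cells are:

* the Newton triangle of $C_0$;
* the $3n-1$ rectangles $[-i-1,-i]\times[0,3]$, for $0\le i\le3n-2$;
* one parallelogram along the hypotenuse of the triangle.

Each of the $3n$ quadrilaterals carries a curve of the form (2), up to $y\mapsto-y$ or the change of chart. All these curves are nonsingular, and all edge polynomials have simple roots. By Viro's patchworking theorem [Vi2], the real curve $\{C=0\}$ is obtained by gluing the curves of the cells along their common edges, quadrant by quadrant.

There are $3n$ interior edges: the segments $\{-i\}\times[0,3]$ for $0\le i\le3n-2$, and the hypotenuse. By $(*)$, the short arcs at each interior edge close up into two ovals, one in $\{x>0\}$ and one in $\{x<0\}$.

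At the edge with index $i$, both ovals lie in $\{(-1)^iy>0\}$. Inside them, $C$ has the sign of $x^{-i}p(|y|)$ between the relevant roots of $p$. Hence $-xyC$ has sign $(-1)^{i+1}$ inside the oval in $\{x>0\}$, and is negative inside the other. The hypotenuse behaves like the edge $i=0$. So $\frac32n-1$ of these $6n$ ovals have positive sign.

The long arcs in $\{x<0\}$ join into one arc. It crosses the axis at $5n$ points, in the order of their abscissas. The long arcs in $\{x>0\}$ also join into one arc. It crosses the axis $n$ times in the triangle, and crosses $y=\infty$ once in each quadrilateral.

Write
$$\widehat C=-x^{3n-1}C=a_0+a_1y+a_2y^2+a_3y^3\in\mathcal P_6 .$$
Since $3n-1$ is odd, $y\widehat C$ has the sign of $-xyC$. By the preceding paragraph and the table, $\widehat C$ satisfies (a) and (b).

The top coefficient is
$$a_3=-x^{3n-1}\Bigl(1-\theta x+\sum_{i=1}^{3n-1}\theta^{i^2}(-x)^{-i}\Bigr).$$
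It has $3n$ simple positive roots and is positive for $x<0$. For $1\le i\le3n-2$, the long arc in $\{x>0\}$ contains an upper cap passing through the edge with index $i$. This cap avoids the axis and lies on side $(-1)^i$. On its gap, $a_3$ has sign $(-1)^{i+1}$. So these $3n-2$ upper caps are negative.

**Step 3: adding three rows.** Apply Lemma 3 three times, starting with $\widehat C$ in the role of $g$. In the role of $f$ take, up to positive factors,
$$a_3+Ny,\qquad N+Py,\qquad P+y .$$
The result is
$$f=\widehat C+\delta_1Ny^4+\delta_2Py^5+\delta_3y^6\in\mathcal P_6,\qquad 1\gg\delta_1\gg\delta_2\gg\delta_3>0 .$$

A graph $y=-\varphi_0/\varphi_1$ has a negative lower cap over each gap of $\varphi_0$ on whose closure $\varphi_1>0$. It has a negative upper cap, avoiding the axis, over each gap of $\varphi_1$ on whose closure $\varphi_0>0$. So the caps match at all three steps.

We obtain new ovals over the $3n-2$ gaps of $a_3$ found above, over all gaps of $N$, and over all gaps of $P$. By Lemma 3, the sign of $yf$ just inside them is, respectively, that of $a_3$, negative, and that of $P$. The count is as follows.

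| Origin | Ovals | With $yf>0$ just inside |
|---|---|---|
| $C_0$ | $3n-2$ | $0$ |
| Interior edges | $6n$ | $\frac32n-1$ |
| Gaps of $a_3$ | $3n-2$ | $\frac32n-1$ |
| Gaps of $N$ | $2n-1$ | $0$ |
| Gaps of $P$ | $n-1$ | $\frac12n-1$ |
| Total | $15n-6$ | $\frac72n-3$ |

Properties (a)–(c) persist under small perturbations in $\mathcal P_6$. By Bertini's theorem, we may therefore assume that the complex curve $B_f$ is nonsingular. ∎

The complex curve $B_f$ is connected, because any two compact curves in $Z$ intersect.

## 4. The second piece

A *J-point* of a real curve in $Z$ will mean a real point at which the curve consists of three real analytic graphs over the $x$-line, any two of which differ by a function vanishing to order exactly two. This is a singularity of type $J_{10}$, also called an infinitely near triple point.

In this section the fibre coordinate of $Z$ is called $w$. We keep $\beta$ and $c$ from Proposition 4. Their degrees are $4m$ and $20m$, and $c>0$ on $[0,\infty)$. Choose real polynomials as follows.

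* $s$ is monic of degree $9m$, with simple real roots, all smaller than $z_1$.
* $d$ is monic of degree $2m$, with simple real roots. One lies in $(0,x_1)$, and the other $2m-1$ lie in $(x_n,\infty)$.
* $u$ has degree less than $4m$, and $u(x_i)=s(x_i)^2/\sqrt{c(x_i)}>0$ for all $i$.
* $a_*$ has degree less than $8m$, and $s^2u\,a_*\equiv cu^2+s^4\pmod{\beta^2}$. This is possible because $su$ is coprime to $\beta$.

For a large real number $M$, put
$$a=a_*+M\beta^2d,\qquad \ell=\beta w-u,\qquad q=\frac{c\ell^2+as^2\ell+s^4}{\beta^2},\qquad g=\ell q .\tag{3}$$
The numerator of $q$ is
$$c\beta^2w^2+(as^2-2cu)\beta w+(cu^2-as^2u+s^4).$$
The last term is divisible by $\beta^2$, by the choice of $a_*$. At each $x_i$ we have $s^4=cu^2$, so $as^2=2cu$ and $a(x_i)=2\sqrt{c(x_i)}$. Thus $q$ is a polynomial.

Comparing degrees gives $\ell\in\mathcal P_2$, $q\in\mathcal P_7$ and $g\in\mathcal P_9$. The polynomial $g$ is cubic in $w$, with leading coefficient $\beta c=f(x,0)$.

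**Proposition 5.** *For large $M$ the following hold.*

* **(a)** *The curve $\{g=0\}\subset Z$ has two irreducible components, $D=\{\ell=0\}$ and $\Gamma=\{q=0\}$. Its only singularities are $9m$ J-points, one over each root of $s$.*
* **(b)** *$g$ has $6m-1$ ovals, and is positive just inside exactly $m-1$ of them.*
* **(c)** *$g$ has a positive upper cap over every gap of $\beta$, and a negative upper cap over every gap of $c$.*
* **(d)** *The rest of the real part of the normalization consists of two arcs. One has its ends at $w=\infty$ over $x_1$ and $x_n$. The other has its ends at $w=\infty$ over $z_1$ and $z_{5n}$.*

*Proof.* The discriminant of $q$ with respect to $w$ is $s^4\Delta$, where
$$\Delta=\frac{a^2-4c}{\beta^2}=\frac{a_*^2-4c}{\beta^2}+2Ma_*d+M^2\beta^2d^2 .$$
Since $s$ and $\beta$ are coprime, $\Delta$ is a polynomial. Its degree is $12m$.

Choose small disjoint intervals in $(0,\infty)$ around the $6m$ roots of $\beta d$. For large $M$, the polynomial $\Delta$ is positive at their endpoints. It is also negative somewhere in each interval:

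* at $x_i$, because $a_*(x_i)>0$ and $d(x_i)<0$;
* near a root of $d$, because $a$ has a zero there, at which $\Delta=-4c/\beta^2$.

So all $12m$ roots of $\Delta$ are simple and positive, with two in each interval. The subset $\{\Delta\ge0\}$ of $\mathbb RP^1$ consists of $6m-1$ bounded intervals and one arc through $\infty$ containing $(-\infty,0]$. Increasing $M$, we also have $a>0$ on $(-\infty,0]$.

(a) The curve $D$ is the graph $w=u/\beta$. The curve $\Gamma$ has no vertical component, since $c$ and $s^4\Delta$ have no common zero on $\mathbb P^1$. It is irreducible because $\Delta$ is not a square.

Away from the roots of $s$, the discriminant has only simple zeros, so $\Gamma$ is nonsingular there. By (3), $D$ and $\Gamma$ meet only over the roots of $s$. These statements include $x=\infty$, since $\beta$, $c$, $s$ and $\Delta$ have full degree.

On $\Gamma$, the function $\eta=s^2/\ell$ satisfies
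$$\eta^2+a\eta+c=0.\tag{4}$$
Near a root of $s$, this equation has two distinct nonzero real analytic solutions $\eta_\pm$. The three branches of $\{g=0\}$ there are $\ell=0$ and $\ell=s^2/\eta_\pm$. They form a J-point.

(b) Over each bounded interval of $\{\Delta\ge0\}$ we have $c>0$ and $\beta s\ne0$, and $\Gamma$ has an oval there. Since $a^2\ge4c>0$, the sign of $a$ on the interval is constant. For large $M$ it is the sign of $d$ on the corresponding gap of $\beta d$.

By (4), both $\eta$ and $\ell$ have the sign of $-a$ on the oval. The function $\ell$ is affine in $w$, so it has this sign inside the oval as well. As $q<0$ there, $g$ has the sign of $a$. Finally, $d$ is positive on exactly $m-1$ gaps of $\beta d$.

(c) Over a gap of $\beta$, the graph $w=u/\beta$ tends to infinity at both ends with the sign of $\beta$, because $u(x_i)>0$. Since $c>0$ there, this is a positive upper cap.

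Over $[z_1,z_{5n}]$, consider the solution
$$\eta_+=\frac{-2c}{a+\sqrt{a^2-4c}}$$
of (4). It vanishes exactly at the roots of $c$, and has the sign of $-c$. The corresponding branch is $w=(u+s^2/\eta_+)/\beta$. At both ends of each gap of $c$, it tends to infinity with the sign of $-\beta c$. So it forms negative upper caps.

(d) The first arc is the rest of $\mathbb RD$. The normalization of the closure of $\Gamma$ is the hyperelliptic curve $\zeta^2=\Delta$. It has a single real circle over the arc of $\{\Delta\ge0\}$ through $\infty$. Removing the branch $\eta_+$ over $[z_1,z_{5n}]$ from this circle leaves the second arc. ∎

## 5. Gluing while keeping the singular points

Write $f=\beta c+y\,h(x,y)$. Let $V\subset\mathcal P_9$ be the subspace of polynomials of degree at most $3$ in $w$. For $\gamma\in V$ put
$$G_{\varepsilon,\gamma}(x,w)=\gamma(x,w)+\varepsilon w^4h(x,\varepsilon w).$$
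For $\gamma=g$ this is the polynomial of Lemma 3. We must correct $\gamma$ so that the J-points survive. The argument is in the spirit of Shustin's patchworking of singular curves [Sh], and we check the required transversality directly.

**Lemma 6.** *There are $\gamma_\varepsilon\in V$ and $\psi_\varepsilon\in\mathbb R[x]$ with $\deg\psi_\varepsilon<18m$, depending continuously on small $\varepsilon$, such that $\gamma_0=g$ and*
$$G_{\varepsilon,\gamma_\varepsilon}\in(w-\psi_\varepsilon,\ s^2)^3 .$$

*Proof.* Let $S=\mathbb R[x,w]$. Choose $\psi_0$ of degree less than $18m$ with $\beta\psi_0\equiv u\pmod{s^2}$. The polynomial $\beta$ is invertible modulo every power of $s$. Hence
$$I:=(w-\psi_0,s^2)=(\ell,s^2),$$
and $g\in I^3$ by (3).

Consider the polynomial map of finite-dimensional real vector spaces
$$(\varepsilon,\gamma,\psi)\longmapsto G_{\varepsilon,\gamma}(x,\,w+\psi-\psi_0)\in S/I^3 .$$
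It vanishes at $(0,g,\psi_0)$. By the implicit function theorem, it suffices to prove that its partial differential
$$(\dot\gamma,\dot\psi)\longmapsto\dot\gamma+\dot\psi\,\partial_wg\pmod{I^3}\tag{5}$$
is surjective. We use the exact sequence
$$S/I^2\xrightarrow{\ \cdot\,\ell\ }S/I^3\longrightarrow S/(\ell,s^6)=\mathbb R[x]/(s^6)\longrightarrow0 .$$

In the last quotient, $\partial_wg=\beta q=s^4/\beta$. So the terms $\dot\psi\,\partial_wg$ give all multiples of $s^4$. The space $V$ contains all polynomials in $x$ of degree at most $36m=\deg s^4$. Therefore the image of (5) maps onto this quotient.

Let $V'\subset\mathcal P_7$ be the subspace of polynomials of degree at most $2$ in $w$. Then $\ell V'\subset V$, so it remains to show that $V'\to S/I^2$ is surjective. We have
$$\dim V'=(20m+1)+(24m+1)+(28m+1)=72m+3,$$
$$\dim S/I^2=36m+18m=54m .$$
We must therefore bound the dimension of the kernel by $18m+3$.

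For $r\in V'$, write $\beta^2r=\tilde c\,\ell^2+r_1\ell+r_0$. The three coefficients are polynomials in $x$, of degrees at most $20m$, $28m$ and $36m$. If $r\in I^2$, then $s^2\mid r_1$ and $s^4\mid r_0$. So
$$\beta^2r=\tilde c\,\ell^2+\tilde a\,s^2\ell+\mu s^4,\qquad\deg\tilde a\le10m,\quad\mu\in\mathbb R .$$
Divisibility of the right side by $\beta^2$ gives
$$\tilde as^2\equiv2\tilde cu\pmod\beta,\qquad \tilde cu^2-\tilde as^2u+\mu s^4\equiv0\pmod{\beta^2}.$$
It follows that $\tilde c\equiv\mu c\pmod\beta$, and that $\tilde a$ is determined modulo $\beta^2$ by $\mu$ and $\tilde c$. The kernel thus has dimension at most
$$1+(16m+1)+(2m+1)=18m+3.\qquad∎$$

For small $\varepsilon>0$ define
$$F(x,y)=\varepsilon^3G_{\varepsilon,\gamma_\varepsilon}(x,y/\varepsilon)\in\mathcal P_9,\qquad B=\{F=0\}\subset Z .$$
The coefficient of $y^9$ is nonzero, so $B$ is compact.

**Proposition 7.** *The curve $B$ is irreducible over $\mathbb C$, and its only singularities are $9m$ J-points. The real part of its normalization has at least $90m-7$ components. Among them are $90m-9$ ovals of $F$. The polynomial $F$ is positive just inside $19m-5$ of these ovals, and negative just inside the other $71m-4$.*

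*Proof.* We use the three zones from the proof of Lemma 3, now over the whole complex $x$-line $\mathbb P^1$. Here $|y|$ and $|w|$ are measured in the norm $|\cdot|/(1+|x|^2)^{n/2}$.

In the zone $|y|\ge\lambda$, the function $F/y^3$ tends to $f$. So $B$ is there a small deformation of $B_f$ with $6n$ small discs removed. This part is nonsingular and connected.

In the neck, $F/y^3$ and its $x$-derivative are close to $\beta c$ and its derivative. So $B$ consists there of $6n$ nonsingular annuli, one near each root of $\beta c$.

In the zone $|w|\le1/\lambda$, the polynomial $G_{\varepsilon,\gamma_\varepsilon}$ tends to $g$. By Lemma 6,
$$s^{-6}\,G_{\varepsilon,\gamma_\varepsilon}(x,\ \psi_\varepsilon+s^2t)$$
is a polynomial in $(x,t)$ depending continuously on $\varepsilon$. For $\varepsilon=0$, over each root of $s$, it is a cubic in $t$ with three distinct real roots. Hence, over a fixed disc around that root, the three branches of $B$ in this zone are
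$$w=\psi_\varepsilon+s^2t_j(x),\qquad j=1,2,3,$$
where the $t_j$ are real analytic and take distinct values. So the J-points persist and no other singularities appear. In this zone, the normalization of $B$ is a small deformation of that of $D\cup\Gamma$.

The annuli join the parts coming from $D$ and from $\Gamma$ to the connected part coming from $B_f$. Thus the normalization of $B$ is connected, and $B$ is irreducible.

By Propositions 4(b) and 5(c), the caps of $f$ and $g$ match over all gaps of $\beta$ and of $c$. As in Lemma 3, we obtain the following ovals.

| Origin | Ovals | With $F>0$ just inside |
|---|---|---|
| Ovals of $f$ | $60m-6$ | $14m-3$ |
| Ovals of $g$ | $6m-1$ | $m-1$ |
| Gaps of $\beta$ | $4m-1$ | $4m-1$ |
| Gaps of $c$ | $20m-1$ | $0$ |
| Total | $90m-9$ | $19m-5$ |

It remains to find two more real components. Exactly four half-branches of $\mathbb RB_f$ at the axis are not used by the caps. They start at $x_1$, $x_n$, $z_1$ and $z_{5n}$.

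Let $\kappa$ be the sign of $\beta c$ on $(z_{5n},x_1)$. Since $n$ is even, $\beta c$ has sign $-\kappa$ on the first and last gaps of $\beta$, and on the first and last gaps of $c$. The caps over gaps of $\beta$ are positive, so the unused half-branches at $x_1$ and $x_n$ lie on side $\kappa$. The caps over gaps of $c$ are negative, so those at $z_1$ and $z_{5n}$ lie on side $-\kappa$.

The axis separates the cylinder $\mathbb RZ$. So the two remaining arcs of $\mathbb RB_f\smallsetminus\{y=0\}$ join $x_1$ to $x_n$, and $z_1$ to $z_{5n}$. This is the same pairing as in Proposition 5(d). The four arcs therefore glue into two further real components of the normalization of $B$. ∎

## 6. Proof of Theorem 1

### The double cover

Blow up each J-point of $B$. The strict transform has an ordinary triple point on the exceptional curve; blow up that point too. Let $W$ be the resulting real surface.

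Over the $i$-th J-point, let $A_i$ be the strict transform of the first exceptional curve, and $A_i'$ the second exceptional curve. Then $A_i^2=-2$, $A_i'^2=-1$ and $A_i\cdot A_i'=1$. The strict transform $\widetilde B$ of $B$ is nonsingular, and is disjoint from $E$ and from all the $A_i$. If $\Phi$ denotes the class of a fibre, then
$$\widetilde B\sim9E+36m\Phi-\sum_i(3A_i+6A_i'),$$
$$K_W\sim-2E-(4m+2)\Phi+\sum_i(A_i+2A_i').$$
Hence $\widetilde B^2=162m$ and $K_W\cdot\widetilde B=18m-18$, so $\widetilde B$ has genus $90m-8$. By Proposition 7 and Harnack's inequality, $\mathbb R\widetilde B$ has exactly $90m-7$ components.

The odd part of the divisor of the rational function $F$ on $W$ is the nonsingular curve
$$R=\widetilde B+E+\sum_iA_i\sim2L,\qquad L=5E+18m\Phi-\sum_i(A_i+3A_i').$$
So the equation $z^2=F(x,y)$ defines a nonsingular real projective surface $Y$, a double cover of $W$ branched along $R$. We have
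$$K_W+L\sim3E+(14m-2)\Phi-\sum_iA_i'.\tag{6}$$
The formulas for double covers [BHPV, V.22] and Noether's formula give
$$\chi(\mathcal O_Y)=2+\tfrac12L\cdot(K_W+L)=23m-3,$$
$$K_Y^2=2(K_W+L)^2=78m-24,\qquad \chi(\mathbb CY)=198m-12 .$$

### $Y$ is simply connected

We use the following special case of a theorem of Nori [No, Prop. 3.27]. Let $C$ be a nonsingular irreducible curve with $C^2>0$ on a nonsingular complex projective surface $W$, and let $C'$ be a curve transverse to $C$. Then the kernel of $\pi_1(W\smallsetminus(C\cup C'))\to\pi_1(W\smallsetminus C')$ is abelian.

Take $C=\widetilde B$ and $C'=E\cup\bigcup_iA_i$. The surface $W\smallsetminus C'$ contains $Z$ minus finitely many points as a Zariski open subset, so it is simply connected. Therefore $\pi_1(W\smallsetminus R)$ is abelian. It is normally generated by a meridian of $\widetilde B$, so it is cyclic with this generator.

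The fundamental group of the preimage of $W\smallsetminus R$ in $Y$ is then generated by the square of that meridian. This loop bounds a small disc in $Y$, transverse to the ramification curve. Hence $\pi_1(\mathbb CY)=1$. In particular,
$$p_g(Y)=23m-4,\qquad b_*(\mathbb CY)=198m-12 .$$

### $Y$ is maximal

Let $W_+$ be the closure of $\{F>0\}$ in $\mathbb RW$. It is a compact surface with boundary $\mathbb RR$. It has no closed component, since $\mathbb RW$ is connected. The real part $\mathbb RY$ is the double of $W_+$ along its boundary.

A compact connected surface with $k\ge1$ boundary circles has Euler characteristic at most $2-k$. Its double therefore has total Betti number at least $2k$. The number of circles in $\mathbb RR$ is
$$(90m-7)+1+9m=99m-6 .$$
Thus $b_*(\mathbb RY)\ge198m-12=b_*(\mathbb CY)$, and $Y$ is maximal.

### The number of real components

Let $\nu_+$ and $\nu_-$ be the numbers of components of $\mathbb RW\smallsetminus\mathbb RR$ inside and outside $W_+$. Then $b_0(\mathbb RY)=\nu_+$.

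The surface $\mathbb RW\smallsetminus\mathbb RC'$ is connected, because it contains a punctured cylinder as a dense subset. Removing the $90m-7$ disjoint circles of $\mathbb R\widetilde B$ from it gives
$$\nu_++\nu_-\le90m-6 .$$

Each of the $90m-9$ ovals of Proposition 7 separates $\mathbb RW$, so the regions just inside them are distinct. Two more regions lie on the two sides of $\mathbb RE$, outside all the ovals. These two have opposite signs, because $F$ has odd degree in $y$. Hence
$$\nu_+\ge19m-4,\qquad\nu_-\ge71m-3 .$$
So $\nu_+$ is either $19m-4$ or $19m-3$. By (1) and Rokhlin's congruence, $\nu_+\equiv p_g+1=23m-3\pmod4$. Therefore
$$b_0(\mathbb RY)=19m-3 .$$

### The minimal model

The ramification curves over the $A_i$ are $9m$ disjoint real $(-1)$-curves. Let $X_m$ be obtained by contracting them. Each contraction lowers both total Betti numbers by one, and preserves $\pi_1$, $p_g$ and the number of real components. So $X_m$ is a simply connected M-surface with
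$$K^2=87m-24,\qquad b_*=189m-12,\qquad p_g=23m-4,\qquad b_0(\mathbb RX_m)=19m-3 .$$
It follows that
$$h^{1,1}=b_*-2-2p_g=143m-6,\qquad b_1(\mathbb RX_m)=b_*-2b_0=151m-6 .$$

Finally, write the fibre of $W$ over the $i$-th root of $s$ as $\Phi_i+A_i+A_i'$. By (6),
$$K_W+L\sim3E+(5m-2)\Phi+\sum_i(\Phi_i+A_i).$$
So $X_m$ has an effective canonical divisor supported on the curves lying over $E$, over a general fibre, and over the $\Phi_i$. These curves are irreducible, and the canonical class has degrees $2m-2$, $6$ and $5$ on them, respectively. It is therefore nef. Since $K^2>0$, the surface $X_m$ is minimal of general type. ∎
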